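\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Lat}{\mathcal L}
\newcommand{\rt}{\rho_\triangle}
\newcommand{\hn}{\hat n}

\begin{document}

\title{Bose condensation and triangular droplet order in the dipole-blockaded gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations indicate that planar bosons with a flat-topped dipolar repulsion form a triangular crystal of phase-coherent droplets. We study the exact many-body ground state of this model, for every pair potential $\min(1,r^{-s})$ with $s>2$, with bounds that are uniform in the volume. When the chemical potential $\mu$ and the droplet occupancy $n$ are large, we prove that the particles locally form equal droplets on a triangular lattice, whose spacing we find exactly. When $n\ge e^{C\sqrt\mu}$, the same state has off-diagonal long-range order, with condensate fraction at least $c/\sqrt\mu$. A translation-invariant cavity interaction, whose strength may vanish as $\mu\to\infty$, turns the local order into macroscopic Bragg peaks, so that both long-range orders coexist. Without the cavity, crystalline order at infinite distance remains open.
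\end{abstract}

\maketitle

\section{Introduction: when is a droplet crystal phase coherent?}

Whether one system of bosons can be both a crystal and a condensate has been debated since the work of Penrose and Onsager \cite{PO}. Gross found periodic solutions of the mean-field equation \cite{Gross}, and soft-core repulsions later became the standard way to produce them \cite{PR,Henkel}. Such forces favor clusters of particles, with a spacing almost independent of the density \cite{Likos}. Cinti \emph{et al.} \cite{Cinti} simulated the two-dimensional dipole-blockaded gas and found a triangular crystal of droplets connected by tunneling. In the review of Sinha and Sinha \cite{Review}, this simulation is the many-body evidence that continuum supersolids (SSs) prefer the triangular structure.

Rigorous results treat the two orders separately. For soft-core forces, density modulation has been established in classical and Gross--Pitaevskii theory \cite{ABJ,Suto,LN}. The universal optimality of the triangular lattice, conjectured by Cohn and Kumar \cite{CK}, was proved recently \cite{UO}. Related advances cover its uniqueness \cite{FP}, classical Wigner crystals \cite{MS} and mean-field vortex lattices \cite{DFS}. Off-diagonal long-range order (ODLRO) in the thermodynamic limit is known for half-filled lattice gases, including those with an imposed modulation \cite{ALSSY}, and now also for dilute hard spheres in three dimensions \cite{BEC}. We know of no earlier proof of either order for the many-body Hamiltonian of Ref.~\cite{Cinti}.

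This paper has two aims: (i) to derive the triangular droplet structure from that Hamiltonian, and (ii) to prove that its ground state is Bose condensed. No ansatz or mean-field approximation is made. For (i), we use the auxiliary functions of Ref.~\cite{UO} and observe that they also lie below the flat-topped potential. For (ii), we insert a worldline along a random route and estimate a second moment. Averaging over routes that seldom meet is due to Benjamini, Pemantle and Peres \cite{BPP}, and has been used for perturbed lattices \cite{PS} and disordered spin systems \cite{AMMSS,GS}. Our reconnection step is modeled on the swap move of the worm algorithm \cite{Worm}.

Section~\ref{model} defines the model and states the theorem. Density ordering is proved in Sec.~\ref{order} and phase coherence in Sec.~\ref{coh}. Section~\ref{outlook} discusses what remains open, and two appendices supply the technical estimates.

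\section{The dipole-blockaded gas and its cavity extension}
\label{model}

We set the blockade radius and $\hbar^2/2m$ equal to one, fix $s>2$, and put
\begin{equation}
V(x)=\min(1,|x|^{-s}).
\end{equation}
The dipolar case is $s=3$. Let $\Lat$ be the triangular lattice of spacing $d$ and density $\rt$, where
\begin{equation}
d^{\,s}=\Big(\frac s2-1\Big)\zeta_s,\qquad
\zeta_s=\sum_{(i,j)\ne(0,0)}(i^2+ij+j^2)^{-s/2},\qquad \rt=\frac{2}{\sqrt3\,d^2}.
\label{spacing}
\end{equation}
The bosons live on the torus $\Omega=\mathbb R^2/L\Lat$, with $L$ an integer. Configurations are extended periodically to the plane, and $f_L(x)=\sum_{u\in L\Lat}f(x+u)$. On Fock space,
\begin{equation}
H=\sum_i(-\Delta_i-\mu)+v\sum_{i<j}U(x_i-x_j),\qquad
U(x)=V_L(x)+\frac{\eta}{|\Omega|}\sum_{j=1}^2(1-\cos G_j\!\cdot x).
\label{ham}
\end{equation}
Here $v>0$, and $G_1,G_2$ are shortest vectors generating the reciprocal lattice of $\Lat$. For $\eta=0$ this is the model of Ref.~\cite{Cinti}. For $\eta>0$ it includes an infinite-range interaction of ring-cavity type \cite{Ring}, whose constant part has no effect at fixed particle number. In both cases $H$ is invariant under all translations.

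Let $E_0$ be the lowest energy. It is attained, since the repulsion grows quadratically with the particle number. Let $N$ be any minimizing particle number and $\Psi$ the normalized ground state in that sector. This state is unique, positive and translation invariant. The two orders are measured by
\begin{equation}
N_0=\langle a_0^\dagger a_0\rangle,\qquad
S(k)=\frac1N\langle|\rho_k|^2\rangle,\qquad \rho_k=\sum_i e^{ik\cdot x_i},
\end{equation}
where $a_0$ annihilates the constant orbital and $\langle\cdot\rangle$ is the expectation in $\Psi$. It is convenient to replace $v$ by the parameter $n$:
\begin{equation}
b=\frac{s}{s-2},\qquad n=\frac{\mu}{bv},\qquad \delta=\mu^{-1/2}+n^{-1}.
\end{equation}
Throughout, $c$ and $C$ are positive constants that depend only on $s$ and may change from line to line.

\medskip\noindent\textbf{Theorem.} \emph{There are $\mu_0,L_0$ and $\eta_0\in(0,1]$, depending only on $s$, such that the following hold for $\mu\ge\mu_0$, $n\ge1$, $0\le\eta\le\eta_0$ and all $L\ge L_0$.}
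\begin{enumerate}
\item[(a)] \emph{(Triangular droplets.) We have $|N/(nL^2)-1|\le C\delta^{1/2}$. For each $r>0$ and $\epsilon\in(0,\frac12)$ there is $\delta_0(r,\epsilon,s)>0$ with the following property. Suppose $\delta\le\delta_0$, and fix a disk of radius $r$. With $\Psi^2$-probability at least $1-\epsilon$ there is a rotated and translated copy of $\Lat$ such that every site in the disk has between $(1-\epsilon)n$ and $(1+\epsilon)n$ particles within distance $\epsilon$, and at most $\epsilon n$ particles in the disk are farther than $\epsilon$ from this lattice.}
\item[(b)] \emph{(ODLRO.) If $n\ge e^{C\sqrt\mu}$, then $N_0/N\ge c/\sqrt\mu$.}
\item[(c)] \emph{(Bragg peaks.) If $\eta>0$, then $S(G)/N\ge1-C|G|^2\delta/\eta$ for every reciprocal lattice vector $G\neq0$.}
\end{enumerate}

Parts (a) and (b) include $\eta=0$. For $s=3$ the known lattice sum $\zeta_3\approx11.034$ gives $d\approx1.767$. The limiting ratio of droplet occupancy to mean density is then $1/\rt\approx2.70$, close to the estimate $2.79$ quoted in Ref.~\cite{Cinti}. For $C\delta\le\eta\le\eta_0$ and $n\ge e^{C\sqrt\mu}$, parts (b) and (c) give both long-range orders as $L\to\infty$ with all other parameters fixed.

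We turn first to the arrangement of the droplets.

\section{Density ordering of the droplets}
\label{order}

\subsection{A sharp bound on the interaction energy}

Write $g_\alpha(x)=e^{-\alpha|x|^2}$, and let $\sum'$ run over $u\in\Lat\setminus\{0\}$. We use the following computer-assisted theorem \cite{UO}, as stated in Proposition~4.1 of Ref.~\cite{FP} and rescaled to density $\rt$. \emph{For every $\alpha>0$ there is a real radial Schwartz function $h_\alpha$ with}
\begin{equation}
h_\alpha\le g_\alpha,\qquad \hat h_\alpha\ge0,\qquad
h_\alpha=g_\alpha\ \text{on }\Lat\setminus\{0\},\qquad
\rt\hat h_\alpha(0)-h_\alpha(0)=\sum\nolimits' g_\alpha(u).
\label{magic}
\end{equation}
Here $\hat h_\alpha(0)=\int h_\alpha$. Poisson summation over the dilated lattice $t\Lat$ gives $h_\alpha(0)+\sum' g_\alpha(tu)\ge t^{-2}\rt\hat h_\alpha(0)$, with equality at $t=1$. The derivatives at $t=1$ must therefore agree, so
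\begin{equation}
b_\alpha:=\rt\hat h_\alpha(0)=\sum\nolimits'\alpha|u|^2g_\alpha(u),\qquad
c_\alpha:=h_\alpha(0)=\sum\nolimits'(\alpha|u|^2-1)g_\alpha(u).
\end{equation}
A function with nonnegative Fourier transform is largest at the origin. Hence $e^{-\alpha d^2}\le c_\alpha\le1$, and
\begin{equation}
h_\alpha\le V_\alpha:=\min(c_\alpha,g_\alpha).
\end{equation}
For a finite positive measure $\nu$ on $\Omega$, put $m=\nu(\Omega)/L^2$ and $I_f=|\Omega|^{-1}\iint f_L(x-y)\,\nu(dx)\nu(dy)$. Keeping only the zero mode in the Fourier series of $I_{h_\alpha}$, we obtain
\begin{equation}
D_\alpha:=I_{V_\alpha}-\rt b_\alpha m^2\ge0.
\end{equation}

Now integrate against $\sigma(d\alpha)=\alpha^{s/2-1}d\alpha/\Gamma(s/2)$. Equation~\eqref{spacing} says that $\sum'|u|^{-s}=2/(s-2)$, and so
\begin{equation}
\int g_\alpha(x)\,d\sigma=|x|^{-s},\qquad\int b_\alpha\,d\sigma=b,\qquad\int c_\alpha\,d\sigma=1.
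\end{equation}
Thus the caps $c_\alpha$ add up exactly to the cap of $V$. Since $c_\alpha\ge e^{-\alpha d^2}$, strictly for large $\alpha$, we also get $d>1$.

The function $W=V-\int V_\alpha\,d\sigma$ is continuous and nonnegative. It is strictly positive for $0<|x|<d$, for two reasons. First, $c_\alpha=O(\alpha e^{-\alpha d^2})$ is smaller than $g_\alpha(x)$ for large $\alpha$, so $\int V_\alpha\,d\sigma<|x|^{-s}$. Second, Poisson summation shows that $1-c_\alpha=\partial_\alpha[\alpha\sum_{u\in\Lat}g_\alpha(u)]$ is exponentially small as $\alpha\to0$. Hence $g_\alpha(x)<c_\alpha$ for small $\alpha$, and $\int V_\alpha\,d\sigma<1$. We have shown that
\begin{equation}
I_V=\rt b\,m^2+I_W+\int D_\alpha\,d\sigma\ \ge\ \rt b\,m^2.
\label{classical}
\end{equation}
Equality holds for $\nu=m\sum_{u\in\Lat}\delta_u$. The triangular cluster crystal therefore minimizes the interaction energy among all distributions of the same mass.

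\subsection{Effect of zero-point motion}

From now on $\nu=n^{-1}\sum_i\delta_{x_i}$, so that $m=N/(nL^2)$. Inserting Eq.~\eqref{classical} in Eq.~\eqref{ham} gives the identity
\begin{align}
\frac{H}{\mu nL^2}+\frac12={}&\frac{-\sum_i\Delta_i}{\mu nL^2}+\frac{(m-1)^2}{2}
+\frac{I_W+\int D_\alpha\,d\sigma}{2b\rt}\notag\\
&+\frac{\eta\rt m^2}{2b}\sum_{j=1}^2\Big(1-\frac{|\rho_{G_j}|^2}{N^2}\Big)-\frac{mV_L(0)}{2bn}.
\label{identity}
\end{align}
The last term removes the self-interaction, and all other terms on the right are nonnegative.

For an upper bound on $E_0$, take the coherent state of $\phi(x)=\sqrt n\sum_{u\in\Lat}\ell^{-1}\chi((x-u)/\ell)$. Here $\ell=\mu^{-1/4}$, and $\chi$ is smooth, real, radial, normalized in $L^2$ and supported in the unit disk. Its energy is $\int(|\nabla\phi|^2-\mu\phi^2)+\frac v2\iint U\phi^2\phi^2$, and its kinetic part is $CnL^2\ell^{-2}$. The potential $V$ is constant near the origin. Because $d>1$, it is smooth near every other site $u$, with second derivatives $O(|u|^{-s-2})$. Linear terms in its Taylor expansion vanish by symmetry. The interaction energy, cavity term included, is thus $\mu nL^2[\frac12+O(\ell^2)]$, and
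\[
E_0/(\mu nL^2)\le-\tfrac12+C\mu^{-1/2}.
\]
Comparison with Eq.~\eqref{identity} gives first $m\le C$, and then
\begin{equation}
\frac{\langle-\sum_i\Delta_i\rangle}{\mu nL^2}+(m-1)^2+\langle I_W\rangle+\int\langle D_\alpha\rangle\,d\sigma
+\eta m^2\sum_{j=1}^2\Big(1-\frac{S(G_j)}N\Big)\le C\delta.
\label{excess}
\end{equation}
This proves the density estimate in (a). It also proves (c), because $1-\cos G\cdot x\le C|G|^2\sum_j(1-\cos G_j\cdot x)$. If $m<\frac12$, then $\delta\ge c$ and (c) is trivial.

We write $\hn(f)=\sum_if(x_i)$, and $\hn(B)$ for the number of particles in a set $B$. Since $\langle I_V\rangle\le C$ and $V=1$ on the unit disk, translation invariance gives, for any unit square $B$,
\begin{equation}
\langle\hn(B)\rangle=\rt mn,\qquad\langle\hn(B)^2\rangle\le Cn^2.
\label{moments}
\end{equation}

\subsection{Triangular order}

Take any sequence of parameters with $\delta\to0$, with $L$ and $\eta$ allowed to vary. By Eq.~\eqref{moments}, along a subsequence the random measure $\nu$ converges in law, in the vague topology, to a stationary random measure $\nu_\infty$ of intensity $\rt$. By Eq.~\eqref{excess} we may also assume $\langle D_\alpha\rangle\to0$ for almost every $\alpha$. Mean pair energies per unit area with nonnegative continuous kernels are lower semicontinuous. Hence $\nu_\infty$ has $W$-energy zero, and $V_\alpha$-energy at most $\rt b_\alpha$ for almost every $\alpha$.

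The first fact implies that $\nu_\infty=\sum_jm_j\delta_{y_j}$ almost surely, with distinct points at least $d$ apart. Let $\rho'$ be the mean number of points per unit area, and $q$ the mean of $\sum_jm_j^2$ per unit area. Keeping only diagonal terms in the second fact gives $c_\alpha q\le\rt b_\alpha$. Since $b_\alpha/c_\alpha\to1$ as $\alpha\to\infty$, we get $q\le\rt$.

As in Ref.~\cite{FP}, we finish with circle packing. In a planar set of separation at least $d$, every Voronoi cell has area at least $1/\rt$, with equality only for the regular hexagon of inradius $d/2$ centered at its point \cite{FT}. Thus $\rho'\le\rt$. The mean of $\sum_j(m_j-1)^2$ per unit area is
\[
q-2\rt+\rho'\le0,
\]
so all $m_j=1$ and $\rho'=\rt$. By stationarity, the mean sum of cell areas per unit area is the probability that $\nu_\infty\ne0$. The equality $\rho'=\rt$ therefore forces $\nu_\infty$ to be nonzero, with every cell such a hexagon, almost surely. So $\nu_\infty$ is the counting measure of a rigid copy of $\Lat$.

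The event in (a) contains a vague neighborhood of each such measure, so its probability tends to one along the subsequence. The original sequence was arbitrary, which proves (a).

It remains to show that the droplets share a common phase.

\section{Phase coherence from the insertion of a worldline}
\label{coh}

In this section $n\ge e^{C_*\sqrt\mu}$, where $C_*$ is chosen last. No other constant depends on it.

\subsection{Time slabs}

Put $K=H-E_0\ge0$, $\tau=\mu^{-1/2}$ and $T=e^{-\tau K}$. We regard Fock vectors as functions of finite sets $X\subset\Omega$, with measure $dX=d^jx/j!$ on $j$-point sets. Then
\[
a(f)\Phi(X)=\int f(z)\Phi(X+z)\,dz,\qquad a^\dagger(f)\Phi(Y)=\sum_{z\in Y}f(z)\Phi(Y-z),
\]
where $\pm$ adds or removes an element and $f$ is real.

Similarly, let $\omega$ be a finite set of paths $[0,\tau]\to\Omega$. Build $d\omega$ in the same way from the Wiener measure $P(dp)=dx\,dx'\,P_{x,x'}(dp)$ with generator $\Delta$, where $P_{x,x'}$ is the unnormalized bridge measure. The factorials give the rule
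\begin{equation}
\int d\omega\sum_{p\in\omega}F(\omega-p,p)=\int d\omega\int P(dp)\,F(\omega,p).
\label{mecke}
\end{equation}
The action of $\omega$ is
\[
\mathcal S(\omega)=\sum_{\{p,q\}\subset\omega}J(p,q)-\tau(\mu|\omega|+E_0),\qquad J(p,q)=v\int_0^\tau U(p(t)-q(t))\,dt\ge0.
\]
For $F\ge0$, define the operator $T[F]$ by
\begin{equation}
\langle\Phi,T[F]\Phi'\rangle=\int d\omega\,e^{-\mathcal S(\omega)}F(\omega)\,\Phi(\omega(0))\,\Phi'(\omega(\tau)).
\end{equation}
The Feynman--Kac formula says that $T[1]=T$. The norm of $T[F]$ increases with $F$, and the Cauchy--Schwarz inequality gives
\begin{equation}
\|T[FF']\|^2\le\|T[F^2]\|\,\|T[F'^2]\|.
\label{cs}
\end{equation}

To control the tail of the interaction we use, for $R\ge1$, the weights
\begin{equation}
w_R(x)=\sum_{u\in L\Lat}(R^2+|x+u|^2)^{-s/2}+\frac\eta{|\Omega|},\qquad w=w_1.
\end{equation}
They obey $|\nabla w_R|\le sw_R$, $w_R\le w\le C$, $\int_\Omega w_R\le CR^{2-s}+\eta$ and $U\le Cw$.

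Given a center $y$, call a path \emph{regular} if it stays within distance $3R$ of $y$ and both its endpoints are within distance $2R$. Let $k(\omega)$ be the number of regular paths, and set
\[
Z(\omega)=\sum_{p\in\omega}\int_0^\tau w(p(t)-y)\,dt.
\]
Appendix~\ref{appA} shows that, for a suitable constant $R=R(s)\ge2$,
\begin{equation}
\|T[e^{\beta Z}]\|\le e^{C\beta n\tau}\quad(0\le\beta\le c\mu),\qquad\qquad
\|T[(1+k)^{-1}]\|\le C/n.
\label{slab}
\end{equation}
These are norms on the whole Fock space. They express that a slab is rarely overcrowded near $y$, and rarely short of regular paths. We take $L_0$ large enough that disks of radius $3R$ embed in $\Omega$.

Let $P^{\rm r}_{x,x'}$ be the restriction of $P_{x,x'}$ to regular paths, and $\pi(x,x')$ its mass. A bridge stays within distance $R$ of the segment joining its endpoints with probability at least $c$. Therefore
\begin{equation}
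e^{-C\sqrt\mu}\le\pi(x,x')\le e^{C\sqrt\mu}\qquad\text{for }|x-y|,|x'-y|\le2R.
\label{heat}
\end{equation}

\subsection{One insertion}

A \emph{route} is a sequence $y_0,\dots,y_M$ with steps of length at most one. Let $B_j$ be the unit square centered at $y_j$. In slab $j$, regularity refers to the center $y_j$.

Given $\omega$ and points $z\in B_j$, $z_+\in B_{j+1}$, we add a particle as follows. Choose uniformly among $k(\omega)+1$ options: one of the regular paths $r$, or none. If $r$ is chosen, replace it by two independent normalized regular bridges, $p$ from $z$ to $r(\tau)$ and $q$ from $r(0)$ to $z_+$. If none is chosen, add a single normalized regular bridge $p=q$ from $z$ to $z_+$. The result $\tilde\omega$ has endpoint sets $\omega(0)+z$ and $\omega(\tau)+z_+$, and $k(\tilde\omega)=k(\omega)+1$.

By Eq.~\eqref{mecke}, the image of $e^{-\mathcal S(\omega)}d\omega\,dz\,dz_+$ is $\lambda_j\,e^{-\mathcal S(\tilde\omega)}d\tilde\omega$ times counting measure on the marks $z\in\tilde\omega(0)$, $z_+\in\tilde\omega(\tau)$. To write the density $\lambda_j$, let $p$ be the path starting at $z$ and $q$ the path ending at $z_+$. It vanishes unless $z\in B_j$, $z_+\in B_{j+1}$ and $p,q$ are regular. In that case
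\begin{equation}
\lambda_j(\tilde\omega;z,z_+)=\frac1{k(\tilde\omega)}\times
\begin{cases}
\displaystyle\int\frac{P^{\rm r}_{q(0),p(\tau)}(dr)\;e^{\mathcal S(\tilde\omega)-\mathcal S(\tilde\omega-p-q+r)}}{\pi(z,p(\tau))\,\pi(q(0),z_+)},&p\ne q,\\[12pt]
e^{\mathcal S(\tilde\omega)-\mathcal S(\tilde\omega-p)}/\pi(z,z_+),&p=q.
\end{cases}
\label{lambda}
\end{equation}
Since $J\ge0$ and $\mu>0$, each exponent is at most the interaction of $p$ and $q$ with the other paths of $\tilde\omega$, hence at most $CvZ(\tilde\omega)$. With Eq.~\eqref{heat},
\begin{equation}
\lambda_j\le A/k,\qquad A=\exp(C\sqrt\mu+CvZ).
\label{crude}
\end{equation}

\subsection{Two insertions}

Take a second route, and denote its quantities by primes. Consider square-integrable functions $u(Y,z,z')$ of a configuration with two marks $z,z'\in Y$, which may coincide. The measure is $dY$ times counting measure. Define
\begin{equation}
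\langle u,\mathcal T_j\tilde u\rangle=\int d\tilde\omega\,e^{-\mathcal S(\tilde\omega)}\sum_{z,z',z_+,z'_+}
\lambda_j(\tilde\omega;z,z_+)\,\lambda'_j(\tilde\omega;z',z'_+)\,
u(\tilde\omega(0),z,z')\,\tilde u(\tilde\omega(\tau),z_+,z'_+).
\end{equation}
The kernel is nonnegative, so it suffices to test on nonnegative functions. Split $\mathcal T_j=\mathcal T_j^{\rm sh}+\mathcal T_j^{\rm dis}$, according to whether $\{p,q\}$ and $\{p',q'\}$ share a path or are disjoint. Call slab $j$ \emph{close} if $|y_j-y'_j|\le6R$.

\emph{Shared part.} This part vanishes unless the slab is close. For fixed $\tilde\omega$ it is a finite matrix, with rows $(p,p')$ and columns $(q,q')$. Its entries are at most $AA'/(kk')$. At most $4\min(k,k')kk'$ of them are nonzero, since one of four coincidences must occur. Its Hilbert--Schmidt norm is therefore at most $3AA'(1+k)^{-1/2}$. Using Eqs.~\eqref{cs} and \eqref{slab}, with $\beta=Cv$ and $vn\tau=\sqrt\mu/b$, we find
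\begin{equation}
\|\mathcal T_j^{\rm sh}\|\le3\|T[A^4]\|^{1/4}\|T[A'^4]\|^{1/4}\|T[(1+k)^{-1}]\|^{1/2}\le e^{C\sqrt\mu}n^{-1/2}=:\varepsilon.
\label{shared}
\end{equation}
We may take $C\ge1$ here, and $\varepsilon\le1$ for large $C_*$.

\emph{Disjoint part.} Here both insertions can be undone. Write $\tilde\omega=\hat\omega+\theta+\theta'$, where $\theta=p+q-r$, or $\theta=p$ if $p=q$. The action contains only pair interactions, so with $J$ extended bilinearly,
\begin{equation}
\mathcal S(\tilde\omega-\theta)+\mathcal S(\tilde\omega-\theta')-\mathcal S(\tilde\omega)=\mathcal S(\hat\omega)-J(\theta,\theta').
\end{equation}
Substitute Eq.~\eqref{lambda} and use Eq.~\eqref{mecke} to return $r$ and $r'$ to the configuration. The disjoint part becomes an integral against $e^{-\mathcal S(\hat\omega)}d\hat\omega\,dz\,dz_+\,dz'\,dz'_+$. Apart from the test functions, its integrand is a sum over at most $(\hat k+1)(\hat k'+1)$ pairs of options, where $\hat k=k(\hat\omega)$. Each term is the average over normalized bridges of
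\[
e^{J(\theta,\theta')}\big/\big[k(\tilde\omega)\,k'(\tilde\omega)\big].
\]
All paths in $\theta$ and $\theta'$ are regular for their respective centers, so $J(\theta,\theta')\le Cv\tau\,w(y_j-y'_j)$.

If the slab is not close, then $k(\tilde\omega)=\hat k+1$ and $k'(\tilde\omega)=\hat k'+1$, and the denominators cancel the number of options. If it is close, then $k(\tilde\omega)\ge\max(\hat k,1)$, because $\theta'$ removes at most one path. The same holds for $k'$. In all cases the integrand is at most
\[
e^{Cv\tau w(y_j-y'_j)}\Big[1+\mathbf 1_{\rm close}\Big(\frac6{1+\hat k}+\frac6{1+\hat k'}\Big)\Big].
\]
This bound does not involve the marks. They can be integrated out by the map
\[
\Pi_ju(X)=\int_{B_j\times B'_j}u(X+z+z',z,z')\,dz\,dz',
\]
which is a contraction since the squares have unit area. We have $v\tau=\sqrt\mu/(bn)\le\varepsilon$, and $w(y_j-y_j')\ge c$ on close slabs. Equations~\eqref{slab} and \eqref{shared} now give
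\begin{align}
\langle u,\mathcal T^{\rm dis}_j\tilde u\rangle&\le[1+C\varepsilon\,w(y_j-y'_j)]\,\|\Pi_ju\|\,\|\Pi_{j+1}\tilde u\|,\label{dis}\\
\|\mathcal T_j\|&\le1+C\varepsilon\,w(y_j-y'_j).\label{step}
\end{align}

Fix $M=\lceil2dL\rceil$. For any $x,x'\in\Omega$, Appendix~\ref{appB} constructs a random route from $x$ to $x'$ such that two independent copies satisfy
\begin{equation}
\mathbb E\exp\Big[c\sum_{j=0}^Mw(y_j-y'_j)\Big]\le2.
\label{routes}
\end{equation}
For small $\varepsilon$, the product of the bounds \eqref{step} therefore has mean at most $2$, however large the torus is.

\subsection{Condensate fraction}

Tile the unit square $B$ centered at $x$ by squares $Q_i$ of side $\ell=1/\lceil\kappa\mu^{1/4}\rceil$, where $\kappa$ is a large constant. Let $\Xi$ be the projection onto $\hn(B)\le\kappa n$, and define
\begin{equation}
a_i=\ell^{-1}a(\mathbf 1_{Q_i}),\qquad\Phi_i=a_i^\dagger\Xi\Psi\ge0,\qquad\Theta_x=\sum_ia_i\Phi_i.
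\end{equation}
The operator $\hn(B)-\sum_ia_i^\dagger a_i$ is nonnegative and commutes with $\Xi$. By the Poincar\'e inequality on each $Q_i$, its expectation is at most $C\ell^2$ times the kinetic energy in $B$. That energy is at most $Cn\sqrt\mu$, by Eq.~\eqref{excess} and $\delta\le2\mu^{-1/2}$. Together with Eq.~\eqref{moments}, this gives
\begin{equation}
\langle\Psi,\Theta_x\rangle=\sum_i\|\Phi_i\|^2\ge\rt mn-\frac{Cn}\kappa-\frac{Cn}{\kappa^2}\ge cn,
\label{source}
\end{equation}
once $\kappa$ is fixed large enough. We now choose $C_*$ so that $\varepsilon\le c\ell^2$ and $\ell^{-2}\le n$. Then also $\sum_i\|\Phi_i\|^2\le\langle\hn(B)\rangle+\ell^{-2}\le Cn$.

Make the same construction at $x'$, and denote it by bars. Glue $M$ slabs $\tilde\omega_0,\dots,\tilde\omega_{M-1}$ along configurations $Y_0,\dots,Y_M$. Let $\mathcal M$ be the positive measure on these histories, and on index pairs $(i,i')$, with weight
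\[
\Phi_i(Y_0)\prod_je^{-\mathcal S(\tilde\omega_j)}\,\bar\Phi_{i'}(Y_M).
\]
Since $T$ has a nonnegative kernel, its total mass is at most $\ell^{-2}\mathcal G(x,x')$, where
\[
\mathcal G(x,x')=\langle a^\dagger(\mathbf 1_B)\Psi,\,T^Ma^\dagger(\mathbf 1_{\bar B})\Psi\rangle.
\]
Averaging over the random route, define
\begin{equation}
\Lambda=\ell^{-2}\,\mathbb E\sum_{z_0\in Y_0\cap Q_i}\ \sum_{z_1\in Y_1}\cdots\sum_{z_{M-1}\in Y_{M-1}}\ \sum_{z_M\in Y_M\cap\bar Q_{i'}}\ \prod_{j=0}^{M-1}\lambda_j(\tilde\omega_j;z_j,z_{j+1}).
\end{equation}

To compute the first moment of $\Lambda$, undo the insertion in every slab. Each insertion is a probability kernel, and each intermediate mark ranges over a set of unit area. The two end marks produce $a_i$ and $\bar a_{i'}$. Hence
\begin{equation}
\int\Lambda\,d\mathcal M=\langle\Theta_x,T^M\Theta_{x'}\rangle.
\end{equation}
The second moment is
\begin{equation}
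\int\Lambda^2d\mathcal M=\mathbb E\langle u,\mathcal T_0\cdots\mathcal T_{M-1}\bar u\rangle,\qquad
u(Y,z,z')=\ell^{-2}\sum_i\mathbf 1_{Q_i}(z)\mathbf 1_{Q_i}(z')\Phi_i(Y).
\end{equation}
The cutoff $\Xi$ gives $\|u\|\le C\ell^{-2}n^{3/2}$. Also $\Pi_0u=\sum_ia_i^2\Phi_i$ lies in the range of $\Xi$. For a unit vector $\Phi$ in that range,
\[
\sum_i\|a_i^{\dagger2}\Phi\|^2\le(\kappa n+2\ell^{-2})^2\le Cn^2,
\]
so $\|\Pi_0u\|\le Cn^{3/2}$ by duality and Cauchy--Schwarz. The same bounds hold for $\bar u$. Use Eqs.~\eqref{shared} and \eqref{dis} in the first and last slabs, and Eqs.~\eqref{step} and \eqref{routes} in the others. The result is
\begin{equation}
\int\Lambda^2d\mathcal M\le2\big(Cn^{3/2}+C\varepsilon\ell^{-2}n^{3/2}\big)^2\le Cn^3.
\end{equation}
The Cauchy--Schwarz inequality for $\mathcal M$ now yields
\begin{equation}
\langle\Theta_x,T^M\Theta_{x'}\rangle^2\le Cn^3\ell^{-2}\,\mathcal G(x,x').
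\end{equation}

Finally, average over $x,x'\in\Omega$, and let $\Theta$ be the average of $\Theta_x$. As operators, $|\Psi\rangle\langle\Psi|\le T^M\le1$. The left side therefore averages to at least
\[
\langle\Theta,T^M\Theta\rangle^2\ge\langle\Psi,\Theta\rangle^4\ge cn^4.
\]
The average of $a^\dagger(\mathbf 1_B)$ is $|\Omega|^{-1/2}a_0^\dagger$, so $\mathcal G$ averages to at most $(N_0+1)/|\Omega|$. We conclude that
\begin{equation}
N_0+1\ge c\,n\ell^2|\Omega|\ge c\,n|\Omega|/\sqrt\mu.
\end{equation}
The right side exceeds $2$ for large $C_*$, and $N\le Cn|\Omega|$. This proves (b).

\section{Discussion and outlook}
\label{outlook}

We have derived the two main features of the phase found in Ref.~\cite{Cinti} from its Hamiltonian. The triangular structure is selected among all configurations, and a macroscopic fraction of the particles occupies one orbital at arbitrarily large volume.

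The dependence on $\mu$ agrees with a heuristic picture. A droplet has area of order $\mu^{-1/2}$, which suggests a zero-momentum fraction of that order for fully coherent droplets. Tunneling between neighbors is of order $e^{-c\sqrt\mu}$, so coherence should be lost when $\ln n\ll\sqrt\mu$. We have proved neither of these converse statements. Our constants are also not explicit, so the theorem says nothing about the particular parameters that were simulated.

The main open question is whether Bragg peaks survive at $\eta=0$. In that case (a) gives crystalline order up to a length that diverges as $\delta\to0$, but does not exclude rare dislocations or grain boundaries. Part (c) reaches infinite distances at the price of a cavity term of relative strength $O(\delta)$. A lower bound on the superfluid fraction, and the Goldstone modes discussed in Ref.~\cite{Review}, are further problems for this model.

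\appendix

\section{Local density bounds}
\label{appA}

We prove Eq.~\eqref{slab}. Take $y=0$, and write $\mathbb D_R$ for the disk of radius $R$. The first two steps use that neither removing nor adding particles can lower the energy below $E_0$. Until $R$ is fixed, the constants are independent of it.

\emph{Removing particles.} Choose $c_1>0$ with $c_1w\le\frac12$, and put $\chi^2=c_1w_R$ and $\vartheta^2=1-\chi^2$. Then $|\nabla\chi|^2+|\nabla\vartheta|^2\le C\chi^2$. For each subset $I$ of the particles let
\[
F_I=\prod_{i\in I}\vartheta(x_i)\prod_{i\notin I}\chi(x_i),\qquad\text{so that}\quad\sum_IF_I^2=1.
\]
The IMS localization formula reads $H=\sum_IF_IHF_I-\hn(|\nabla\chi|^2+|\nabla\vartheta|^2)$. Bound the Hamiltonian of the particles in $I$ below by $E_0$, and drop the kinetic energy of the others. This gives
\[
K\ge v\sum_{i<j}\big[1-\vartheta(x_i)^2\vartheta(x_j)^2\big]U(x_i-x_j)-C\mu\,\hn(\chi^2).
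\]
The bracket is at least $\chi(x_i)^2$. Tile $\Omega$ by cells $Q$ of fixed size and diameter at most one. Within a cell, $U\ge1$ and $w_R$ is comparable to its mean $w_Q$. Thus
\[
K-\mu\,\hn(\chi^2)\ge\sum_Qw_Q\big[cv\,\hn(Q)(\hn(Q)-1)-C\mu\,\hn(Q)\big].
\]
Minimizing each quadratic, with $v\le\mu$ and $\mu/v=bn$, we get
\begin{equation}
K\ge c_1\mu\Big[\hn(w_R)-Cn\int_\Omega w_R\Big].
\label{upper}
\end{equation}
For $0\le\beta\le c_1\mu$ we have $K\ge\beta K/(c_1\mu)$, and hence $K-\beta\hn(w)\ge-C\beta n$. Since $T[e^{\beta Z}]=e^{-\tau[K-\beta\hn(w)]}$, the first bound in Eq.~\eqref{slab} follows.

\emph{Adding particles.} Let $f$ be smooth, real, normalized in $L^2$ and supported in the unit disk. Conjugate $K\ge0$ by the unitary that shifts the Bose field by $e^{i\varphi}\sqrt{n'}f$, and average over $\varphi$. The exchange kernel $f(x)U(x-x')f(x')$ is bounded above, as an operator, by the direct term $U*f^2$. This follows from $U\ge0$ and Cauchy--Schwarz. Hence
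\[
0\le K+n'(\|\nabla f\|^2-\mu)+Cvn'^2+2vn'\,\hn(U*f^2).
\]
We have $U*f^2\le Cw\le C(\mathbf 1_{\mathbb D_R}+w_R)$. Taking $n'$ to be a small constant times $n$, and $\mu_0$ large, gives
\[
K+\mu\,\hn(\mathbb D_R)+\mu\,\hn(w_R)\ge c\mu n.
\]
By Eq.~\eqref{upper}, $\mu\,\hn(w_R)\le CK+C\mu n(R^{2-s}+\eta)$. We fix $R$ large and $\eta_0$ small to absorb the last term, and obtain, for some $c_2>0$,
\begin{equation}
K+\mu\,\hn(\mathbb D_R)\ge c_2\mu n.
\label{lower}
\end{equation}

\emph{Counting regular paths.} Let $k_1$ count the paths that visit $\mathbb D_R$. Let $k_2$ count those among them that do not stay in $\mathbb D_{2R}$. Then $k\ge k_1-k_2$. We have $k_1\ge\tau^{-1}\int_0^\tau\hn(\mathbb D_R)\,dt$. Since $\mu\tau\ge1$, Eq.~\eqref{lower} implies $\tau K+\hn(\mathbb D_R)\ge c_2n$, and so
\begin{equation}
\|T[e^{-k_1}]\|\le e^{-c_2n}.
\label{k1}
\end{equation}

For $k_2$ we use the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}. In each particle-number sector, division by the positive ground state of that sector turns $T$ into a constant, at most one, times the semigroup of a stationary reversible diffusion $X_t$. Let $h$ be smooth, equal to $1$ on $\mathbb D_R$ and to $0$ outside $\mathbb D_{2R}$. Let $\mathsf M_i$ and $\tilde{\mathsf M}_i$ be the martingale parts of $h(x_i)$ in forward and reversed time, both starting from zero.

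The drifts cancel, so every increment of $h(x_i)$ is half the difference of an increment of $\mathsf M_i$ and one of $\tilde{\mathsf M}_i$. Consequently $k_2\le k_\to+k_\leftarrow$, where these count the $i$ for which $|\mathsf M_i|$, respectively $|\tilde{\mathsf M}_i|$, reaches $\frac12$. The $\mathsf M_i$ are orthogonal, and their quadratic variations $[\mathsf M_i]$ sum to at most $CZ$. Stop each when it reaches $\pm\frac12$, and choose $\gamma$ with $\cosh(\gamma/2)=e^4$. The martingale $\prod_i\cosh(\gamma\mathsf M_i)e^{-\gamma^2[\mathsf M_i]/2}$ shows that, for a constant $C_1$,
\[
\mathbb E[e^{4k_\to-C_1Z}\mid X_0]\le1,\qquad\text{and likewise}\qquad\mathbb E[e^{4k_\leftarrow-C_1Z}\mid X_\tau]\le1.
\]
For nonnegative $\phi=\phi(X_0)$ and $\phi'=\phi'(X_\tau)$, H\"older's inequality gives
\[
\mathbb E[\phi\phi'e^{k_2}]\le\mathbb E[\phi^2e^{4k_\to-C_1Z}]^{1/4}\,\mathbb E[\phi'^2e^{4k_\leftarrow-C_1Z}]^{1/4}\,\mathbb E[\phi\phi'e^{C_1Z}]^{1/2}.
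\]
Therefore $\|T[e^{k_2}]\|\le\|T[e^{C_1Z}]\|^{1/2}\le e^{Cn\tau}$. Combining this with Eqs.~\eqref{cs} and \eqref{k1}, and taking $\mu_0$ large, we get $\|T[e^{-k/2}]\|\le e^{-c_2n/4}$. The elementary inequality
\[
(1+k)^{-1}\le\frac4{c_2n}+e^{c_2n/8-k/2}
\]
now proves the second bound in Eq.~\eqref{slab}.

\section{Random routes}
\label{appB}

Let $y_j^0$ move at constant speed along a shortest segment from $x$ to $x'$. Its steps are at most $\frac12$. With independent vectors $\xi_{l,i}$, uniform in the unit disk, set
\begin{equation}
y_j=y_j^0+c_3\sum_{l\ge0}\ \sum_{i\ge1:\,(i+1)2^l\le M}2^{3l/4}\,\xi_{l,i}\,\big(1-|j2^{-l}-i|\big)_+.
\end{equation}
The added tent functions vanish at $j=0$ and $j=M$. They change each step by at most $2c_3\sum_l2^{-l/4}$, which is at most $\frac12$ for small $c_3$.

For two independent copies, let $\mathcal F_j$ be generated by all $\xi_{l,i},\xi'_{l,i}$ with $(i-1)2^l<j$. It determines both routes up to time $j$. For $j<j'<M$, put $t=\min(j'-j,M-j')$. Take the largest $l$ with $2^l\le\max(1,t/2)$, and an integer $i$ nearest to $j'2^{-l}$. The corresponding tent is supported in $[j,M]$, has height at least $\frac12$ at $j'$, and has $2^l\ge t/4$. Its coefficient is independent of $\mathcal F_j$.

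For $L\ge L_0$ the displacement due to this tent does not wrap around the torus. Hence the conditional density of $y_{j'}-y'_{j'}$, given $\mathcal F_j$, is at most $Ct^{-3/2}$. Since $w$ is bounded and $\int_\Omega w\le C$,
\[
\mathbb E\Big[\sum_{j'=j}^Mw(y_{j'}-y'_{j'})\,\Big|\,\mathcal F_j\Big]\le C+C\sum_{t\ge1}t^{-3/2}=:C_2.
\]
As in Khas'minskii's lemma, order the times and condition successively. This bounds the $p$th moment of $\sum_jw(y_j-y'_j)$ by $p!\,C_2^p$. Summing the exponential series proves Eq.~\eqref{routes} with $c=1/(2C_2)$.

\end{document}
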